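\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6.5in, 10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{The subcritical infinite-volume sine-Gordon model and its mass gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
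We construct the sine-Gordon measure on the whole plane for every $\beta\in(0,8\pi)$, every coupling $\zeta>0$ and every bare mass $m\ge0$. It satisfies the Osterwalder--Schrader axioms, is not Gaussian, and has a mass gap comparable to $m+\zeta^{4\pi/(8\pi-\beta)}$. In particular, the massless model generates a mass throughout the subcritical regime.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Initial remarks}

The ultraviolet problem for the two-dimensional sine-Gordon model has been solved for all $\beta<8\pi$. Following \cite{BGN82,NRS86,DH00}, Pelai\v{c} \cite{Pel25} constructed the measure on the unit torus with unit mass, proved that it is non-Gaussian at small coupling, and left the infinite volume limit open. Further finite-volume constructions are given in \cite{Mey26}, for $\beta<\frac67\cdot8\pi$, and in \cite{BRV26}, for the full range. Radu \cite{Rad26} proves a log-Sobolev inequality in the full range, uniform in the volume if the coupling is small compared to the mass.

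Less is known in the infrared. The massive model on the plane is treated in \cite{GM24} for $\beta<6\pi$ and small coupling. For any positive coupling, correlation inequalities give infinite volume limits of the massive field and of the gradient of the massless field, for $\beta<4\pi$ \cite{FP78} and for $\beta<6\pi$ \cite{BW24}, but without a rate of decay. The central prediction is that the massless model has a mass gap for every $\beta<8\pi$. This is Debye screening for the two-component Coulomb gas. It was proved for small $\beta$ by Yang \cite{Yan87} and at the free fermion point $\beta=4\pi$ by Bauerschmidt and Webb \cite{BW24}; see \cite[Section 1.3]{Vih26} for a recent account of the problem.

Here we prove the prediction in the whole range, together with its analogue for every bare mass. The closest recent work concerns the endpoint. Bhattacharya's preprint \cite{Bha26} constructs a theory with positive mass at $\beta=8\pi$, where the stiffness has to be tuned with the cutoff. Its infrared argument also starts from boxes with free boundary conditions and ends with positive association. For integer-valued heights on a fixed lattice, related results are the dichotomy of \cite{Lam22} and the identification of the critical effective temperature $8\pi$ in \cite{Ope26}. We use no result from these three papers.

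\subsection{Structural remarks}

Section \ref{sec:uv} treats short distances. We need the lattice cutoff, which is ferromagnetic, as well as the mollifier cutoff of \cite{Pel25}, which is isotropic, so we give a short proof that they have the same limit. Section \ref{sec:ir} follows the massless model beyond the perturbative scales by correlation inequalities. Its outcome is that the field fluctuates no more than white noise. Section \ref{sec:gap} shows that such a field cannot have long sign clusters, which gives the gap. The tools and the two combinatorial proofs are in the appendices, and we say when each is needed.

\subsection{The model}

Fix $\beta\in(0,8\pi)$ and put $\sigma=1-\frac{\beta}{8\pi}$. We absorb $\sqrt\beta$ into the field, so that the interaction is $\cos\phi$ and the free covariance on the torus $\mathbb T_L^2$ of side $L$ is $\G=\beta(-\Delta+m^2)^{-1}$. There are two choices of a cutoff covariance $\G_\varepsilon$:
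\begin{itemize}
\item the \emph{mollifier cutoff} $\chi_\varepsilon*\G*\chi_\varepsilon$, where $\chi\in\mathcal C^4_c(\R^2)$ is radial with integral $1$;
\item the \emph{lattice cutoff}, where $\Delta$ is the nearest-neighbor Laplacian of mesh $\varepsilon$, the ratio $L/\varepsilon$ is a power of $2$, and integrals are Riemann sums.
\end{itemize}
Let $\mathsf v_\varepsilon$ be the value of $\G_\varepsilon(0)$ for $m=1$ and $L=\infty$. Then $\mathsf v_\varepsilon-\frac\beta{2\pi}\log\varepsilon^{-1}$ converges as $\varepsilon\to0$. With $\gamma[\cdot]$ denoting a centered Gaussian law, define
\begin{equation}\label{model}
\mu[\varepsilon,L,m,\zeta](\dd\phi)\propto\exp\Big(e^{\mathsf v_\varepsilon/2}\int_{\mathbb T^2_L}\zeta\cos\phi\Big)\gamma[\G_\varepsilon](\dd\phi).
\end{equation}
For $L=m=1$ and the mollifier cutoff this is the measure of \cite{Pel25}, up to the normalization of the field and a factor in $\zeta$ which converges to a positive constant. Fields on the torus are extended periodically to the plane. We write $\phi(f)=\int\phi f$.

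Constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\beta$ unless stated otherwise. In Section \ref{sec:uv} and Appendix \ref{app:scale} they may also depend on $\chi$.

\begin{thm}\label{main}
Let $\beta\in(0,8\pi)$ and $\zeta>0$. The weak limits
\[
\mu[m,\zeta]=\lim_{L\to\infty}\lim_{\varepsilon\to0}\mu[\varepsilon,L,m,\zeta]\quad(m>0),\qquad\mu[0,\zeta]=\lim_{m\downarrow0}\mu[m,\zeta]
\]
exist on $\mathcal S'(\R^2)$ and do not depend on the choice of cutoff. They are Euclidean invariant, reflection-positive and non-Gaussian. For every $m\ge0$ put $\mm=m+\zeta^{1/(2\sigma)}$. If $f,g\in\mathcal C_c^\infty(\R^2)$ have supports at distance $R\ge0$, then under $\mu[m,\zeta]$
\begin{equation}\label{cluster}
\big|\Cov(\phi(f),\phi(g))\big|+\big|\Cov(e^{i\phi(f)},e^{i\phi(g)})\big|\le C\mm^{-2}e^{-c\mm R}\|f\|_2\|g\|_2 .
\end{equation}
\end{thm}

Note that $\mu[0,\zeta]$ is a law of the field itself and not only of its gradient, so the symmetry $\phi\mapsto\phi+2\pi$ is broken. In the Coulomb gas picture $f$ and $g$ are external charges, which need not be neutral or integer, and \eqref{cluster} says that they are screened.

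\begin{cor}\label{OS}
For all $m\ge0$ and $\zeta>0$, the moments of $\mu[m,\zeta]$ satisfy the Osterwalder--Schrader axioms. The vacuum is unique, and the bottom $M$ of the spectrum of the Hamiltonian on its orthogonal complement satisfies
\[
c\big(m+\zeta^{1/(2\sigma)}\big)\le M\le C\big(m+\zeta^{1/(2\sigma)}\big).
\]
If $m=0$, then $M=c_\beta\,\zeta^{1/(2\sigma)}$ with $0<c_\beta<\infty$.
\end{cor}

\begin{proof}
In Section \ref{sec:rem} we bound the $n$-th moment by $C^nn!\prod_i\|f_i\|$ for a Schwartz norm $\|\cdot\|$. This is the growth condition of \cite{OS75}, and the other axioms are in the theorem. The vectors $e^{i\phi(f)}$, with $f$ compactly supported at positive times, span a dense subspace of the physical Hilbert space. So \eqref{cluster} and the spectral theorem give $M\ge c\mm$. The upper bound is proved in Section \ref{sec:rem}. The last claim follows from the scaling relation \eqref{scaling}.
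\end{proof}

We do not identify $c_\beta$ with the value predicted in \cite{Zam95}. The sign of $\zeta$ matters in the proof. At $m=0$ it can be changed by the shift $\phi\mapsto\phi+\pi$, but for $m>0$ and $\zeta<0$ a phase transition is expected and we claim nothing.

\section{Renormalization group flow}\label{sec:uv}

The approach of this section, a finite-order approximate solution of the Polchinski equation combined with a stochastic control identity, is that of \cite{BG20,GM24,Mey26}; see also \cite{BRV26}. Bounds like Lemma \ref{pert} appear in \cite{Mey26}, and the two contraction mechanisms in its proof are those of \cite{DH00,Pel25}. Positivity of the coupling lets us do without large field regulators.

\subsection{Progressive integration}

Appendices \ref{app:corr} and \ref{app:scale} are needed from here on. In this section the coupling is $\zeta\I_\Omega$ with $\zeta>0$ constant, and there are two settings. On the torus, $\Omega$ is either everything or a disc about the origin. The other setting is a \emph{free square}: a lattice square of side $L$ with Neumann boundary conditions and $m=0$, the field being taken modulo global shifts by $2\pi$. There $\Omega$ is the concentric square of side $L/2$. Put
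\[
z_r=\zeta r^{2\sigma},\qquad r_0=\varepsilon/e,\qquad r_\bullet=c_\bullet\min\{L,m^{-1},\zeta^{-1/(2\sigma)}\}
\]
with $c_\bullet$ a small constant. We assume $\varepsilon\le1\wedge r_\bullet$, and scales $s\le r$ lie in $[r_0,r_\bullet]$.

We have $\G_\varepsilon=\G_{r_0,\infty}$, where $\G_{s,r}=\int_s^r\Gamma_u\frac{\dd u}u$. Let $\psi_{s,r}$ denote a field with law $\gamma[\G_{s,r}]$. Under $\mathbb P$, let $\phi_s$ have law $\gamma[\G_{s,\infty}]$ and independent increments as $s$ decreases. Define
\[
V_{r_0}(\phi)=\zeta e^{\mathsf v_\varepsilon/2}\int_\Omega\cos\phi,\qquad e^{V_r(\phi)}=\E\,e^{V_{r_0}(\phi+\psi_{r_0,r})},\qquad\dd\Q\propto e^{V_{r_0}(\phi_{r_0})}\dd\mathbb P.
\]
For linear functionals $a,b$ of the field, let $(a,b)_s$ be their covariance under $\gamma[\Gamma_s]$, and put $|a|_s^2=(a,a)_s$. The flow equation is
\begin{equation}\label{polch}
s\partial_sV_s=\tfrac12\operatorname{tr}(\Gamma_s\D^2V_s)+\tfrac12|\D V_s|_s^2 .
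\end{equation}
Under $\Q$, the field $\phi_{r_0}$ has law \eqref{model} and $\phi_r$ has law proportional to $e^{V_r}\gamma[\G_{r,\infty}]$. By Girsanov's theorem the process has drift $\Gamma_s\D V_s(\phi_s)$ in the time $-\log s$.

We measure fields by the seminorms $[\phi]_{x,r}=r\operatorname{Lip}(\phi|_{B(x,\kappa r)})$, with $\kappa$ a constant. For every $p<\infty$,
\begin{equation}\label{moments}
\E\,[\psi_{s,r}]_{x,s}^p+\E\,[\phi_s]_{x,s}^p+\Q\,[\phi_s]_{x,s}^p\le C_{p,\kappa}.
\end{equation}
For the Gaussian terms this follows from (D2) and Morrey's inequality. The same proof applies to $\Q$, because $\Q\,e^X\le e^{\E X^2/2}$ for every linear functional $X$ of the process. To see this, use the Cameron--Martin formula and the bound $\E e^{V_{r_0}(\phi_{r_0}+u)}\le\E e^{V_{r_0}(\phi_{r_0})}$ for real $u$. The latter holds term by term in the expansion of $e^{V_{r_0}}$ into imaginary exponentials.

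\subsection{The ansatz}

The Taylor coefficients of $V_r$ in the coupling are given by
\begin{gather*}
V_r^{(1)}(\phi)=\zeta_r\int_\Omega\cos\phi,\qquad\zeta_r=\zeta e^{(\mathsf v_\varepsilon-\G_{r_0,r}(x,x))/2}\quad(x\in\Omega),\\
V_r^{(n)}(\phi)=\int_{r_0}^r\E\,S_s^{(n)}(\phi+\psi_{s,r})\frac{\dd s}s,\qquad S_s^{(n)}=\frac12\sum_{k+l=n}(\D V_s^{(k)},\D V_s^{(l)})_s .
\end{gather*}
By (D3), $r^2\zeta_r$ is comparable to $z_r$.

\begin{defn}
A functional has \emph{order $n$ at scale $r$} if it equals $r^{-2}\int_\Omega u_x\,\dd x$, where, for constants $C,\kappa,p$ which may depend on $n$, each $u_x$ is an even entire function of $\phi|_{B(x,\kappa r)}$, the map $t\mapsto u_x(\phi+t)$ is a trigonometric polynomial of degree at most $n$, and
\begin{equation}\label{order}
|u_x(\phi)|\le Cz_r^n(1+[\phi]_{x,r})^p\exp\big(n\|\operatorname{Im}\phi\|_{\mathrm L^\infty(B(x,\kappa r))}\big).
\end{equation}
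\end{defn}

\begin{lem}\label{pert}
If $U,U'$ have orders $k,l$ at scale $s$, then $(\D U,\D U')_s$ has order $k+l$. Up to an additive constant, $V_r^{(n)}$ has order $n$ at scale $r$.
\end{lem}

\begin{proof}
By Cauchy's estimate, $\D u_x(\phi)[\psi]$ obeys \eqref{order} with an extra factor $C(\|\psi\|_{\mathrm L^\infty(B(x,\kappa s))}+[\psi]_{x,s})$. This factor has bounded moments under $\gamma[\Gamma_s]$. By (D1), $(\D u_x,\D u'_y)_s$ vanishes unless $|x-y|\lesssim s$. Integrating over $y$ gives the first claim.

The second claim is clear for $n=1$. For $n\ge2$, induction gives $S_s^{(n)}=s^{-2}\int_\Omega u_x$ with order $n$. Split $u_x=\sum_{|q|\le n}u_x^q$ so that $u^q_x(\phi+t)=e^{iqt}u^q_x(\phi)$. Each $u^q_x$ is an average of real shifts of $u_x$ against a phase, so it obeys \eqref{order}. Write $\psi=\psi_{s,r}$ and $H=\G_{s,r}(\cdot,x)$.

For $q\ge1$, the Cameron--Martin shift $\psi\mapsto\psi+tH$, continued analytically to $t=i$, gives
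\[
\E\,u_x^q(\phi+\psi)=e^{-(q-1/2)H(x)}\,\E\big[e^{-i\psi(x)}u_x^q\big(\phi+\psi+i(H-H(x))\big)\big].
\]
By (D2), $[H]_{x,s}\lesssim1$. By (D3) the expression therefore obeys \eqref{order} at scale $s$ with a gain of $(s/r)^{\beta/4\pi}$. The case $q\le-1$ is symmetric.

For $q=0$, the function $h(t)=\E\,u_x^0(t(\phi-\phi(x))+\psi)$ is even and entire. Let $\rho=[\phi]_{x,s}\le(s/r)[\phi]_{x,r}$. If $\rho\le1$, then $|h(t)|\lesssim z_s^n$ for $|t|\le1/\rho$, and Schwarz's lemma gives $|h(1)-h(0)|\lesssim z_s^n\rho^2$. If $\rho>1$, we simply multiply the bound \eqref{order} by $\rho^2$. Thus $\E u_x^0(\phi+\psi)-\E u_x^0(\psi)$ gains a factor $(s/r)^2[\phi]^2_{x,r}$.

Since $\beta/4\pi<2$, the contribution of scale $s$ to the density of $V_r^{(n)}$, less a constant, obeys \eqref{order} at scale $r$ with $p$ increased by $2$ and with $z_r^n$ replaced by
\begin{equation}\label{gain}
(r/s)^2z_s^n(s/r)^{\beta/4\pi}=z_r^n(s/r)^{2\sigma(n-1)}.
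\end{equation}
This is integrable against $\dd s/s$.
\end{proof}

\subsection{Analytic control}

Fix $N\ge1$ with $\sigma(N+1)>1$ and put $P_r=\sum_{n\le N}V_r^{(n)}$. It solves \eqref{polch} with the additional term $-\mathcal E_s$ on the right, where
\[
\mathcal E_s=\frac12\sum_{k,l\le N<k+l}(\D V_s^{(k)},\D V_s^{(l)})_s .
\]
Let $\bar P_r=r^{-2}\int_\Omega p_{x,r}$ be $P_r$ without the constants removed in Lemma \ref{pert}. Choose $\kappa$ and $p$ large enough for all orders up to $2N$, and put $w_{x,r}(\phi)=z_r(1+[\phi]_{x,r})^p$. On real fields, $|p_{x,r}|\lesssim w_{x,r}$ and $|\mathcal E_s|\lesssim s^{-2}\int_\Omega w_{x,s}^{N+1}$.

\begin{prop}\label{control}
Let $R_r=Cr^{-2}\int_\Omega w_{x,r}^{N+1}\dd x$ with $C$ large. Then $V_r\ge P_r-R_r$, and
\begin{equation}\label{entropy}
\Q\big[(V_r-P_r+R_r)(\phi_r)\big]+\Q\int_{r_0}^r|\D V_s-\D P_s|_s^2(\phi_s)\frac{\dd s}s\lesssim z_r^{N+1}r^{-2}|\Omega|\eqqcolon\delta_r .
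\end{equation}
\end{prop}

\begin{proof}
Start the process from $\phi$ at scale $r$ and give it a bounded drift $\Gamma_sa_s$. At fixed $\varepsilon$, the functionals $V_s,P_s$ and their derivatives are bounded, and $V_{r_0}=P_{r_0}$. So It\^o's formula gives
\begin{equation}\label{ito}
(V_r-P_r)(\phi)=\E\int_{r_0}^r\Big(\mathcal E_s+\frac12|\D V_s-a_s|_s^2-\frac12|\D P_s-a_s|_s^2\Big)\frac{\dd s}s .
\end{equation}
First take $a_s=s^{-2}\int_\Omega\I_{w_{x,s}\le1}\D p_{x,s}\,\dd x$, evaluated at $\phi_s$. Such a process exists by Girsanov's theorem. Cauchy's estimate, (D1) and (D2) give
\[
\|\nabla\Gamma_sa_s\|_\infty\lesssim s^{-1},\qquad|\D P_s-a_s|_s^2\lesssim s^{-2}\int_\Omega\I_{w_{x,s}>1}w_{x,s}^2\le s^{-2}\int_\Omega w_{x,s}^{N+1}.
\]
The first bound implies $[\phi_s]_{x,s}\le[\phi]_{x,r}+[\psi_{s,r}]_{x,s}+C$. Since $z_s^{N+1}s^{-2}$ is a positive power of $s$, \eqref{moments} and \eqref{ito} yield $V_r-P_r\ge-R_r$.

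Next take $a_s=\D V_s$ and average \eqref{ito} over the $\Q$-law of $\phi_r$. By \eqref{moments}, both $\Q\int|\mathcal E_s|\frac{\dd s}s$ and $\Q R_r$ are $O(\delta_r)$. This gives \eqref{entropy}.
\end{proof}

The function $V_r-P_r+R_r$ is nonnegative and has mean $O(\delta_r)$. Hence the $\Q$-law of $\phi_r$ is within $O(\delta_r)$, in total variation, of
\begin{equation}\label{approx}
\tilde\mu_r\propto e^{\bar P_r-R_r}\gamma[\G_{r,\infty}],\qquad\text{where}\quad\bar P_r-R_r\le Cr^{-2}|\Omega|.
\end{equation}

\subsection{Consequences}

We write $\langle\cdot\rangle$ for the expectation in the measure at hand, and $F(f)=\langle\cos\phi(f)\rangle$.

\begin{prop}\label{uv}\leavevmode
\begin{enumerate}
\item[(a)] On the torus, $\mu[\varepsilon,L,m,\zeta\I_\Omega]$ converges as $\varepsilon\to0$. The limit is the same for both cutoffs, and is unchanged if $\zeta$ is multiplied by $1+o(1)$. If $\Omega$ is a disc, the limit converges as $L\to\infty$ to a rotation invariant measure.
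\item[(b)] If $\Omega$ is the torus, then
\[
F(f)\le e^{-\frac12\G_{r_0,r}(f,f)}+Cz_r\|f\|_1,\qquad\langle\phi(f)^2\rangle^{1/2}\ge\G_{r_0,r}(f,f)^{1/2}-Cz_r\|f\|_1 .
\]
\item[(c)] In a free square with constant coupling $\zeta$, let $\bar\theta$ be the mean of the averages of $\phi$ over the four sides. If $z_L$ is small enough, then $\langle\cos\bar\theta\rangle\gtrsim z_L$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We claim that if $\phi^\varepsilon\to\phi$ in $\mathcal C^1(\mathbb T_L^2;\mathbb C)$, then $V_r^{(n)}(\phi^\varepsilon)-V_r^{(n)}(0)$ converges to a limit which depends only on $\phi$ and not on the cutoff. For $n=1$ this follows from (D4). If it holds below order $n$, then directional derivatives converge too, by Cauchy's formula. By (D4), $\E S_s^{(n)}(\phi^\varepsilon+\psi_{s,r})$ then converges for each $s>0$, and \eqref{gain} dominates the integral over $s$. This proves the claim.

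The functional $R_r$ converges in the same sense. By (D4) and the upper bound in \eqref{approx}, $\tilde\mu_r$ converges for each fixed $r$. Also $\Q|(\phi_{r_0}-\phi_r)(f)|^2\le\G_{r_0,r}(f,f)\lesssim r^2\|f\|_2^2$, so
\[
|F(f)-\tilde\mu_r(\cos\phi(f))|\lesssim\delta_r+r\|f\|_2 .
\]
The right side tends to $0$ with $r$, so $F(f)$ converges. If $\Omega$ is a disc and $f$ has compact support, this bound is uniform in $L$. For large $L$, the limit of $P_r-P_r(0)-R_r$ is rotation invariant, does not depend on $L$, and is a continuous function of the field near $\Omega$. So the last claim follows from (D4). In both limits the characteristic functionals are equicontinuous, since $\langle\phi(f)^2\rangle\le\G_\varepsilon(f,f)$. Weak convergence follows from the L\'evy--Fernique theorem.

(b) Under $\Q$ we have $\phi_{r_0}=\phi_r+\psi_{r_0,r}+b$, where $\psi_{r_0,r}$ is independent of $\phi_r$ and $b=\int\Gamma_s\D V_s\frac{\dd s}s$. It suffices to show $\Q\,b(x)^2\lesssim z_r^2$. By \eqref{moments}, $\Gamma_s\D P_s(x)$ has norm $O(z_s)$ in $\mathrm L^2(\Q)$. The operator norm of $\Gamma_s$ is $O(s^2)$, so the remainder $b'=\int\Gamma_s(\D V_s-\D P_s)\frac{\dd s}s$ satisfies
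\[
\Q\|b'\|_2^2\lesssim r^2\,\Q\int_{r_0}^r|\D V_s-\D P_s|_s^2\frac{\dd s}s\lesssim z_r^{N+1}L^2 .
\]
Translation invariance gives $\Q\,b'(x)^2\lesssim z_r^{N+1}$.

(c) By Lemma \ref{ginibre} we may reduce the coupling to $\zeta\I_\Omega$. Take $r=c_\bullet L$. By (D1), the boundary values of $\phi_{r_0}-\phi_r$ are $\mathbb P$-independent of $(\phi_r,\phi_{r_0}|_\Omega)$, and their average has bounded variance. So it suffices to bound $\Q\cos\bar\theta(\phi_r)=\tilde\mu_r(\cos\bar\theta)+O(z_r^2)$ from below.

The exponent $Y$ in \eqref{approx} is bounded above, so $e^Y=1+Y+O(Y^2)$. This equals $1+V_r^{(1)}+O(z_r^2)$ in $\mathrm L^1(\mathbb P)$. The zero mode is uniform under $\mathbb P$, and therefore
\[
\tilde\mu_r(\cos\bar\theta)=\frac{\zeta_r}2\int_\Omega e^{-\frac12\E(\bar\theta(\phi_r)-\phi_r(x))^2}\dd x+O(z_r^2).
\]
The variance is bounded by (D2), which proves the claim.
\end{proof}

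Write $\mu[0,L,m,\zeta]$ for the limit in (a). A change of variables in \eqref{model} gives
\begin{equation}\label{scaling}
\phi\sim\mu[0,L,m,\zeta\I_\Omega]\quad\Longrightarrow\quad\phi(\lambda\,\cdot)\sim\mu[0,L/\lambda,\lambda m,\lambda^{2\sigma}\zeta\I_{\Omega/\lambda}].
\end{equation}

\section{Large scales}\label{sec:ir}

Fix a constant $\zeta>0$ small enough for Proposition \ref{uv}(c) to apply with $L=1$. We show that in a large free square the averaged field is close to $2\pi\Z$.

\subsection{Free squares}

In a free square of side $2^k$, $k\ge0$, let $\theta=(\theta_E,\theta_N,\theta_W,\theta_S)$ be the averages of $\phi$ over the four extreme columns and rows. This vector is defined modulo $2\pi(1,1,1,1)$. For $a\in\R^4$ let $q(a)$ be the sum of its entries. We call $q(a)$ the \emph{charge} of $a$, and call $a$ \emph{neutral} if $q(a)=0$.

For neutral $a$, the free field variance of $a\cdot\theta$ is at most $\beta|a|^2/2$. Indeed, by Thomson's principle it is at most $\beta$ times the energy of any current with these sources. Take the horizontal current to interpolate linearly from $a_W$ to $-a_E$, the vertical one from $a_S$ to $-a_N$, and use convexity of the square.

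By Lemma \ref{ginibre} the laws of $\theta$ are therefore tight. Given a sequence of dyadic $\varepsilon\to0$, pass to a subsequence along which they converge, for every $k$, to a law $\nu_k$. For $q(a)\in\Z$ put $F_k(a)=\nu_k(\cos a\cdot\theta)$. These functions are nonnegative and have the symmetries of the square. Lemma \ref{ginibre} gives
\begin{gather}
F_k(a+b)F_k(a-b)\ge F_k(a)^2F_k(b)^2,\label{rsd}\\
F_k(a)\ge e^{-\beta|a|^2/4},\qquad\nu_k(e^{a\cdot\theta})\le e^{\beta|a|^2/4}\qquad\text{if }q(a)=0.\label{neutral}
\end{gather}
In particular the family $(\nu_k)$ is tight, and neutral moments converge along convergent subsequences.

Put $\mathsf u=\frac14(1,1,1,1)$ and $y_k=F_k(\mathsf u)$. This will replace the running coupling. We have
\begin{equation}\label{charged}
y_k>0,\qquad F_k(a)\ge y_ke^{-\beta|a|^2/4}\qquad\text{if }q(a)=1.
\end{equation}
For the first claim, let $f$ and $f'$ be the boundary averages of a unit subsquare and of the whole square. Proposition \ref{uv}(c) and monotonicity bound $F(f)$ from below uniformly in $\varepsilon$. The neutral functional $f'-f$ has bounded free variance, and $F(f')\ge F(f)^2F(f'-f)^2$ by \eqref{rsd0}. For the second claim, \eqref{rsd} and \eqref{neutral} show that $\log F_k(a)+\beta|a|^2/4$ is finite and convex on $\{q=1\}$. It is invariant under cyclic permutations, so it is smallest at $\mathsf u$.

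Now divide a square of side $2^{k+l}$ into $K^2$ \emph{cells} of side $2^k$, where $K=2^l$. Let $\theta^i$ be the side averages of cell $i$ and $\Theta$ those of the whole square. For a \emph{wall} $e$ between two cells, let $J_e$ be the difference of the two side averages facing each other across $e$. For a vector $j=(j_e)$, define $j^i\in\R^4$ by $j\cdot J=\sum_ij^i\cdot\theta^i$. We think of $j$ as a current on the graph of cells, with divergence $q(j^i)$.

The bonds across $e$ contribute at least $2^kJ_e^2/(2\beta\varepsilon)$ to the action, and deleting all such bonds makes the cells independent. Let $\nu_{k,K}$ be a subsequential limit of the joint law of the $\theta^i$ in the large square. Under it $J=0$ and $\Theta\sim\nu_{k+l}$. Lemma \ref{ginibre} gives the following \emph{comparison principle}. Cosines have larger means, and neutral linear functionals have smaller variances, under $\nu_{k,K}$ than under the product measure $\nu_k^\otimes$. This remains true
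\begin{itemize}
\item if both measures are weighted by the same factors $\exp(t\cos\sum_ib^i\cdot\theta^i)$, with $t\ge0$ and all $q(b^i)\in\Z$;
\item if the product measure alone is summed over relative shifts of the cells by $2\pi\Z$ and weighted by $e^{-|J|^2/2\eta}$, for any $\eta>0$.
\end{itemize}

\subsection{Growth of the charged sector}

The next lemma is a rigorous form of the energy--entropy argument for a free charge.

\begin{lem}\label{growth}
We have $\limsup_{k\to\infty}y_k>0$.
\end{lem}

\begin{proof}
Suppose $y_k\to0$. Fix $\eta>0$ with $\beta+\eta<8\pi$, and write $\mathsf u\cdot\Theta=\sum_ia^i\cdot\theta^i$. Define
\[
\mathcal J_a=\{j:q(a^i+j^i)\in\Z\text{ for all }i\},\qquad\Psi_a(j)=e^{-\eta|j|^2/2}\prod_iF_k(a^i+j^i),
\]
and define $\mathcal J_0,\Psi_0$ in the same way with $a=0$. Then $\mathcal J_0$ is a closed subgroup and $\mathcal J_a$ is a coset of it. The second form of the comparison principle and Poisson summation over the relative shifts give
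\begin{equation}\label{poisson}
y_{k+l}\ge\int_{\mathcal J_a}\Psi_a\Big/\int_{\mathcal J_0}\Psi_0,
\end{equation}
where both integrals use the Haar measure of $\mathcal J_0$.

Consider a subsequence along which $F_k\to F_\infty$. By \eqref{rsd} and \eqref{neutral}, $\{F_\infty>0\}$ is a subgroup containing the neutral vectors. So it equals $\{q\in d\Z\}$ for an integer $d\ge0$, and $d\ne1$ because $y_k\to0$. Let $\mathcal H\subset\mathcal J_0$ be the subgroup where all $q(j^i)\in d\Z$. By dominated convergence, $\int_{\mathcal H}\Psi_0/\int_{\mathcal J_0}\Psi_0\to1$. For $j_*\in\mathcal J_a$, symmetrizing in $j\mapsto-j$ and using \eqref{rsd} gives
\begin{equation}\label{coset}
\int_{j_*+\mathcal H}\Psi_a\ge\int_{\mathcal H}\sqrt{\Psi_a(j_*+j)\Psi_a(j_*-j)}\,\dd j\ge\Psi_a(j_*)\int_{\mathcal H}\Psi_0 .
\end{equation}

For each of the $K^2/4$ central cells $i_*$ there is a current $j_*$ with
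\[
q(a^i+j_*^i)=\I_{i=i_*},\qquad|j_*|^2\le\tfrac1{2\pi}\log K+C .
\]
To construct it, start with the gradient of the potential kernel of $\Z^2$ centered at $i_*$, which is $x/(2\pi|x|^2)+O(|x|^{-2})$. Its divergence is wrong by $O(1/K)$ on each boundary cell, and these errors sum to zero. Spread each error evenly along the row or column perpendicular to the boundary. Then equalize along rows, and finally along columns. The correcting current is $O(1/K)$ on every wall, so it changes $|j_*|^2$ by $O(1)$.

Since $\sum_i|a^i+j_*^i|^2=2|j_*|^2+O(1)$, the bounds \eqref{neutral} and \eqref{charged} give $\Psi_a(j_*)\ge cy_kK^{-(\beta+\eta)/4\pi}$. As $d\ne1$, the cosets $j_*+\mathcal H$ for different $i_*$ are disjoint. So \eqref{poisson} and \eqref{coset} yield
\[
\liminf y_{k+l}/y_k\ge cK^{2-(\beta+\eta)/4\pi}
\]
along the subsequence, with $c$ independent of $K$ and of the subsequence. Fix $K$ so that the right side exceeds $2$. By tightness, $y_{k+l}\ge2y_k$ for all large $k$. This is impossible, since $0<y_k\le1$.
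\end{proof}

\subsection{Freezing}

\begin{lem}\label{freeze}
The point mass at $\theta=0$ is a limit point of $(\nu_k)$.
\end{lem}

\begin{proof}
By Lemma \ref{growth} there is a subsequence along which $\nu_k\to\nu_\infty$ and $F_\infty(\mathsf u)>0$. By \eqref{rsd} and \eqref{neutral}, $F_\infty$ is then positive on all vectors of integer charge.

\emph{Step 1: the slope vanishes.} Put $\mathsf x=(1,0,-1,0)$, $s_k=\nu_k((\mathsf x\cdot\theta)^2)$ and $X=\sum_i\mathsf x\cdot\theta^i$. Under $\nu_{k,K}$ we have $X=K\,\mathsf x\cdot\Theta$, and functions of $J$ are constant. So for $j\in\mathcal J_0$ and $t\ge0$,
\[
K^2s_{k+l}\le\frac{\nu_k^\otimes(X^2e^{t\cos j\cdot J})}{\nu_k^\otimes(e^{t\cos j\cdot J})}\le K^2s_k .
\]
In particular $s_k$ decreases to some $s\ge0$, and the middle expression for $\nu_\infty$ does not depend on $t$. Thus $X^2$ and $\cos j\cdot J$ are uncorrelated under $\nu_\infty^\otimes$. In terms of $h_a(\tau)=\log F_\infty(a+\tau\mathsf x)$, this says
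\begin{equation}\label{rigid}
\sum_i\big(h_{j^i}''(0)+s\big)+\Big(\sum_ih_{j^i}'(0)\Big)^2=0 .
\end{equation}
Taking $b=\tau\mathsf x$ in \eqref{rsd} and letting $\tau\to0$ shows $h_a''\ge-s$. Hence every term in \eqref{rigid} vanishes.

Take $K=4$. Any $a$ of integer charge equals $j^i$ for an interior cell $i$ and some $j\in\mathcal J_0$, because the other cells are connected and the opposite charge can be routed to one of them. Therefore $h_a''\equiv-s$ for all such $a$. Now let $j$ be a unit current through a single vertical wall. The nonzero $j^i$ are $(1,0,0,0)$ and $(0,0,-1,0)$. By reflection symmetry and evenness they give the same function $h$, and $h(\tau)=h(-1-\tau)$. It follows that $h'(0)=-s/2$. Since $h_0'(0)=0$, the last term of \eqref{rigid} is $s^2$. So $s=0$.

\emph{Step 2: all neutral functionals vanish.} By symmetry it is enough to treat $\theta_W-\theta_S$. For the cell $i$ in column $p$ and row $p'$, counted from the southwest corner, put
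\[
b^i=K^{-2}\big(-(K-p),\;K-p',\;K-p+1,\;-(K-p'+1)\big).
\]
This vector is neutral, and $\sum_ib^i\cdot\theta^i=\Theta_W-\Theta_S$ when $J=0$. Up to a neutral vector of size $O(K^{-2})$, it is a combination of $\mathsf x$ and $(0,1,0,-1)$ with coefficients $O(1/K)$. The comparison principle gives
\[
\nu_{k+l}\big((\theta_W-\theta_S)^2\big)\le\sum_i\nu_k\big((b^i\cdot\theta)^2\big)\lesssim s_k+K^{-2}.
\]
Thus all neutral variances tend to zero along the full sequence.

\emph{Step 3: the phase locks.} By Step 2, $\nu_\infty$ is the law of a constant vector whose entry has some law $\varrho$ on $\R/2\pi\Z$. The Fourier coefficients of $\varrho$ are nonnegative and the first is positive. So $\pi_*=\varrho*e^{\cos}$ has a unique maximum, at $0$. Also $0\in\operatorname{supp}\varrho$, since the Fej\'er means of $\varrho$ at $0$ are at least $1$.

Apply the comparison principle to $\cos\mathsf u\cdot\theta^1$ with the weight $\exp\sum_{i\ne1}\cos(\mathsf u\cdot\theta^i-\mathsf u\cdot\theta^1)$. Under $\nu_{k,K}$, all differences of side averages tend to zero as $k\to\infty$, so there the weight has no effect in the limit. Along our subsequence we obtain
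\[
\liminf y_{k+l}\ge\varrho\big(\pi_*^{K^2-1}\cos\big)\big/\varrho\big(\pi_*^{K^2-1}\big).
\]
The right side tends to $1$ as $K\to\infty$. Together with Step 2 this proves the lemma.
\end{proof}

Weakly coupled frozen cells form a height model at low temperature, to which a polymer expansion applies. It can only control sources which are too weak to push a large region into another minimum of the potential. For a function $g$ which is constant on the unit squares of the grid, we therefore define
\[
\|g\|_\natural=\sup_Q\frac1{\operatorname{side}(Q)}\int_Q|g|,
\]
the supremum being over squares made of unit squares. The following is proved in Appendix \ref{app:poly}.

\begin{prop}\label{white}
There are $t_*,K_*,L_*>0$, depending on $\beta$ and $\zeta$, with the following property. Consider the lattice torus with dyadic $\varepsilon\le1/L_*$ and $L\ge L_*$, with $0<m\le1$, and with a constant coupling at least $\zeta$. If $g$ is constant on unit squares and supported in a square of side $mL$, then
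\begin{equation}\label{W}
\|g\|_\natural\le t_*\quad\Longrightarrow\quad\langle e^{\phi(g)}\rangle\le e^{K_*\|g\|_2^2}.
\end{equation}
\end{prop}

\section{The lower bound on the mass}\label{sec:gap}

\subsection{Sign clusters}

We work on the lattice torus with coupling $\zeta\I_\Omega$, where $\Omega$ is the torus or a disc, and with $m>0$. We call the parameters \emph{normalized} if $\varepsilon^{-1}$ and $L$ are large powers of $2$ and $\mm\in[\mm_*/2,\mm_*]$. The small constant $\mm_*$ is fixed in Lemma \ref{signal}.

Then \eqref{W} holds. If $\Omega$ is the torus, its constants depend only on $\beta$: use Gaussian domination if $m\ge\mm_*/4$, and otherwise Proposition \ref{white} with coupling $(\mm_*/4)^{2\sigma}$. If $\Omega$ is a disc we use Gaussian domination, and constants may also depend on a lower bound for $m$.

A function with mean zero on each unit square has free variance $\lesssim\|f\|_2^2$, by the Poincar\'e inequality. So \eqref{W} and Gaussian domination imply
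\begin{equation}\label{L4}
\langle\phi(f)^4\rangle\lesssim\|f\|_2^4\qquad\text{for $f$ supported in a unit square.}
\end{equation}

As in \cite{Lup16}, interpolate $\phi$ along each bond by an independent Brownian bridge of duration $1$ and variance parameter $\beta$. A \emph{cluster} is the set of sites in a connected component of $\{\phi\ne0\}$. We need two facts.

First, the single-site weight is even. So given the modulus of the interpolated field, the signs of the clusters are independent and uniform. In particular
\begin{equation}\label{signs}
\langle\phi(f)\phi(g)\rangle=\Big\langle\sum_{\mathcal C}\phi(f\I_{\mathcal C})\phi(g\I_{\mathcal C})\Big\rangle,\qquad\Big\langle\Big(\sum_{\mathcal C}\phi(f\I_{\mathcal C})^2\Big)^2\Big\rangle\le\langle\phi(f)^4\rangle .
\end{equation}

Second, condition on a set $\mathcal C$ being a cluster, or being the union of the clusters which meet a given set. Condition also on $\phi|_{\mathcal C}$ and on the time $\tau$ of the first zero along each bond leaving $\mathcal C$. By the strong Markov property, the weight of such a bond depends on its outer endpoint $y$ only through $e^{-\phi(y)^2/2\beta(1-\tau)}$. So the conditional law of $\phi\I_{\mathcal C^c}$ is obtained from the original one by pinning the field to zero on $\mathcal C$ and increasing the quadratic form. Let $F_{\mathcal C}$ be its characteristic function.

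For a unit square $B$, let $B^*$ be the concentric square of side $9$. Diameters are taken in the maximum norm.

\begin{lem}\label{signal}
If $\mm_*$ is small enough, there are functions $g_B$ with $|g_B|\le C_0\I_{B^*}$ and a constant $c_0>0$ such that, for every cluster $\mathcal C$ of diameter at least $10$ and every $B$,
\[
F_{\mathcal C}(g_B)\ge F(g_B)+c_0\I_{\mathcal C\cap B\ne\varnothing}.
\]
\end{lem}

\begin{proof}
Center $B$ at the origin. Fix a smooth $u$ equal to $1$ on $\{|x|_\infty\le2\}$ and to $0$ on $\{|x|_\infty\ge3\}$, and put $g_B=-\Delta u$. Lemma \ref{ginibre} gives $F_{\mathcal C}\ge F$, so assume that $\mathcal C$ meets $B$. With $\mathcal D$ the lattice Dirichlet form, the variance of $\phi(g_B)$ for the free field pinned on $\mathcal C$ is at most
\[
\beta\sup_{v|_{\mathcal C}=0}\big(2\mathcal D(u,v)-\mathcal D(v)\big)=\beta\mathcal D(u)-\beta\inf_{v|_{\mathcal C}=u|_{\mathcal C}}\mathcal D(v).
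\]
The set $\mathcal C$ meets every lattice circuit $\{|x|_\infty=\rho\}$ with $1\le\rho\le4$. If $v=u$ on $\mathcal C$, the one-dimensional Poincar\'e inequality on these circuits gives
\[
\int_{1\le|x|_\infty\le2}|v-1|^2+\int_{3\le|x|_\infty\le4}|v|^2\lesssim\mathcal D(v).
\]
With the Poincar\'e inequality on $[-4,4]^2$, this forces $\mathcal D(v)\ge c_1>0$. By Gaussian domination, $F_{\mathcal C}(g_B)\ge e^{-\beta(\mathcal D(u)-c_1)/2}$.

To bound $F(g_B)$ from above we may enlarge $\Omega$ to the torus. Take $r=\mm_*^{-1/2}$, so that $z_r\le\mm_*^\sigma$. The Fourier representation and (D2) give $\G_{r_0,r}(g_B,g_B)\ge\beta\mathcal D(u)-C(m^2+r^{-2})$. By Proposition \ref{uv}(b), $F(g_B)\le e^{-\beta\mathcal D(u)/2}+O(\mm_*^\sigma)$. Now choose $\mm_*$ small.
\end{proof}

A long cluster thus leaves a trail of slightly raised means in a field which is no noisier than white noise. Such trails can be detected in the plane, however faint they are. Appendix \ref{app:paths} contains the form of this statement that we need.

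\begin{prop}\label{decay}
Let the parameters be normalized, let $R\ge0$ and $mL\ge C(1+R)$, and let $f$ be supported in a unit square. Then
\begin{equation}\label{far}
\Big\langle\sum_{\operatorname{diam}\mathcal C\ge R}\phi(f\I_{\mathcal C})^2\Big\rangle\le Ce^{-cR}\|f\|_2^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{L4} we may assume $R$ is large. Identify unit squares with points of $\Z^2$, with $f$ supported in the square $0$. For $\lambda\ge0$ supported in $[-R,R]^2$, put
\[
g=C_0\sum_B\lambda_B\I_{B^*},\qquad Y=\phi(g)+\sum_B\lambda_B\big(\cos\phi(g_B)-F(g_B)\big).
\]
Both $Y$ and $2\phi(g)-Y$ are increasing functions of $\phi$ with mean zero. By Jensen's inequality, the FKG inequality and \eqref{W},
\[
\langle e^{2Y}\rangle\le\langle e^{2Y}\rangle\langle e^{4\phi(g)-2Y}\rangle\le\langle e^{4\phi(g)}\rangle\le e^{C\|\lambda\|_2^2}\qquad\text{if }\|\lambda\|_\natural\le c .
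\]

Condition as above on $\mathcal C$ being a positive cluster of diameter at least $10$, and let $X(\mathcal C)$ be the set of unit squares it meets. Since $Y$ is increasing, $Y(\phi)\ge Y(\phi\I_{\mathcal C^c})$. The conditional law of $\phi\I_{\mathcal C^c}$ is even. So by Lemma \ref{signal}, the conditional mean of $Y$ is at least $c_0\lambda(X(\mathcal C))$, where $\lambda(X)=\sum_{B\in X}\lambda_B$. Apply the conditional Jensen inequality and sum over such clusters, denoting this sum by $\sum^+$. With \eqref{signs} and \eqref{L4} we get
\[
\Big\langle{\sum_{\mathcal C}}^+\phi(f\I_{\mathcal C})^2e^{c_0\lambda(X(\mathcal C))}\Big\rangle\le\Big\langle e^Y\sum_{\mathcal C}\phi(f\I_{\mathcal C})^2\Big\rangle\lesssim\|f\|_2^2\,e^{C\|\lambda\|_2^2}.
\]
This is the hypothesis of Lemma \ref{paths} for the measure $\mathsf M=\langle\sum^+\phi(f\I_{\mathcal C})^2\delta_{X(\mathcal C)}\rangle$. If $\mathcal C$ contributes to \eqref{far}, then $X(\mathcal C)$ contains a path from $0$ to distance $R/3$. The lemma therefore bounds the contribution of the positive clusters. The negative clusters contribute the same amount.
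\end{proof}

\subsection{Remaining steps}\label{sec:rem}

We now prove Theorem \ref{main} and the two claims deferred in Corollary \ref{OS}. By \eqref{scaling}, any continuum torus measure with $L$ large can be rescaled so that $L$ is a power of $2$ and $\mm\in[\mm_*/2,\mm_*]$. It is then a limit of normalized lattice measures. Second moments converge in all the limits below, by \eqref{L4}.

\emph{The infinite volume limit.} Let $m>0$ and $f\in\mathcal C_c^\infty$. Let $B_R$ be the disc of radius $R$, and let $F^R$ be the characteristic function of the lattice model pinned to zero outside $B_R$. Take $\Omega$ to be the torus or $B_R$, and let $\mathcal C$ be the union of the clusters which meet the complement of $B_R$. Lemma \ref{ginibre} gives $F\le F^R\le F_{\mathcal C}$. So by the independence of the signs and \eqref{far},
\[
0\le F^R(f)-F(f)\le\langle\phi(f\I_{\mathcal C})^2\rangle^{1/2}\le Ce^{-cR}
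\]
for $L$ large, with constants depending also on $f,m,\zeta$. The function $F^R$ is the same for both choices of $\Omega$. Hence the characteristic functions of $\mu[0,L,m,\zeta]$ and $\mu[0,L,m,\zeta\I_{B_R}]$ differ at $f$ by $O(e^{-cR})$, uniformly in large $L$. By Proposition \ref{uv}(a), the limit $\mu[m,\zeta]$ exists and is rotation invariant. Invariance under translations and reflections comes from the mollifier cutoff. Reflection positivity comes from the lattice cutoff, whose measure has nearest-neighbor interactions.

\emph{Clustering.} For $f,g$ supported in unit squares at distance $R$, \eqref{signs} and \eqref{far} give $|\langle\phi(f)\phi(g)\rangle|\lesssim e^{-cR}\|f\|_2\|g\|_2$. Schur's test extends this to all compactly supported $f,g$, with a smaller $c$. By \eqref{newman} the same bound holds for the covariance of the exponentials. Taking limits and undoing the scaling gives \eqref{cluster} for $m>0$.

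\emph{The massless limit.} The constant $\mathsf v_\varepsilon$ does not depend on $m$, so $F(f)$ is monotone in $m$ by Lemma \ref{ginibre}. By \eqref{cluster}, $\langle\phi(f)^2\rangle\lesssim\zeta^{-1/\sigma}\|f\|_2^2$ uniformly in $m$. So the limit $\mu[0,\zeta]$ exists. It inherits invariance, reflection positivity and \eqref{cluster}.

For the remaining claims we rescale so that $\mm=3\mm_*/4$.

\emph{Regularity.} Suppose $\sup_x(1+|x|)^2|f(x)|$ is small, and let $\bar f$ be the average of $f$ over each unit square. Then $\|\bar f\|_\natural$ and $\|f\|_2$ are small. Apply \eqref{W} to $\pm2\bar f$ and Gaussian domination to $\pm2(f-\bar f)$. This gives $\langle e^{|\phi(f)|}\rangle\le C$, first for compactly supported $f$ on the lattice, and then in general by Fatou's lemma. H\"older's inequality gives the moment bound used in Corollary \ref{OS}.

\emph{The upper bound on $M$.} The two-point function is a positive measure by FKG, and its Fourier transform is at most $\beta|p|^{-2}$ by Gaussian domination. So its K\"all\'en--Lehmann representation has no contact term, and the spectral measure has total mass at most $\beta$. It follows that $\langle\phi(g)^2\rangle\le\beta M^{-2}\|g\|_2^2$. On the other hand Lemma \ref{signal} implies $F(g_B)\le1-c_0$, and hence $\langle\phi(g_B)^2\rangle\ge2c_0$. Thus $M\lesssim1$.

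\emph{Non-Gaussianity.} Fix an integer $n$, take $\ell$ small and dyadic, and let $f=\ell^{-2}\I_{[0,n\ell)^2}$. This function puts a unit charge in each of $n^2$ squares of side $\ell$. The variance bound allows us to use it as a test function in all the limits. In a free square of side $\ell$, the difference between the bulk average and $\bar\theta$ has bounded free variance. By \eqref{rsd0} and Proposition \ref{uv}(c), the cosine of the bulk average therefore has mean at least $cz_\ell^2$. Cutting out the $n^2$ squares and removing the mass decreases $F(f)$, so
\[
F(f)\ge(cz_\ell^2)^{n^2}.
\]
If $\mu[m,\zeta]$ were Gaussian, this would give $\langle\phi(f)^2\rangle\le(8\sigma n^2+o(1))\log\ell^{-1}$ as $\ell\to0$. But Proposition \ref{uv}(b) at a fixed $r$, with (D2) and (D3), gives $\langle\phi(f)^2\rangle\ge(\frac\beta{2\pi}n^4-o(1))\log\ell^{-1}$. For large $n$ these bounds are incompatible. \qed

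\appendix

\section{Correlation inequalities}\label{app:corr}

Consider a probability measure on a finite-dimensional space with density proportional to
\[
\exp\Big(-\tfrac12A(\phi,\phi)+\sum_\alpha t_\alpha\cos\phi(a_\alpha)\Big),\qquad A>0,\quad t_\alpha\ge0 .
\]
The monotonicity below is due to Ginibre \cite{Gin70} and Fr\"ohlich and Park \cite{FP78}. Inequality \eqref{rsd0} is the sine-Gordon form of an inequality of Regev and Stephens-Davidowitz \cite{RS17}, whose work was brought to bear on height functions in \cite{AHPS21}.

\begin{lem}\label{ginibre}
The function $F(f)=\langle\cos\phi(f)\rangle$ is nondecreasing in $A$ and in each $t_\alpha$, while $\langle e^{\phi(f)}\rangle$ and $\langle\phi(f)^2\rangle$ are nonincreasing. In particular we have \emph{Gaussian domination}: $F(f)\ge e^{-A^{-1}(f,f)/2}$ and $\langle e^{\phi(f)}\rangle\le e^{A^{-1}(f,f)/2}$. Moreover,
\begin{equation}\label{rsd0}
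F(f+g)F(f-g)\ge F(f)^2F(g)^2 .
\end{equation}
\end{lem}

\begin{proof}
Write two independent copies as $\phi=u+v$ and $\phi'=u-v$. Their joint density is proportional to $\exp(-A(u,u)-A(v,v)+2\sum t_\alpha\cos u(a_\alpha)\cos v(a_\alpha))$. Expanding the last term shows that $(H,H')\mapsto\E[H(u)H'(v)]$ is a positive semidefinite form.

The differences between the two copies of $\cos\phi(f)$, $\cosh\phi(f)$ and $\phi(f)^2$ are
\[
-2\sin u(f)\sin v(f),\qquad2\sinh u(f)\sinh v(f),\qquad4u(f)v(f).
\]
This fixes the sign of the covariance of any two such observables, and monotonicity follows by differentiation. Finally, $\E[\cos u(f+g)\cos v(f-g)]=F(f)F(g)$ and $\E[\cos u(f)\cos v(f)]=F(f)$. So \eqref{rsd0} is the Cauchy--Schwarz inequality for the form.
\end{proof}

Pinning the field to zero is a limit of increases of $A$. Free squares are limits of massive measures as $m\to0$, provided the observables and weights are invariant under the shift by $2\pi$ of each connected component. The lemma therefore applies to both.

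The lattice measures \eqref{model} are ferromagnetic, so increasing functions are positively correlated \cite{FKG71}. The functions $\phi(|f|)\pm\cos\phi(f)$ and $\phi(|f|)\pm\sin\phi(f)$ are increasing. As in \cite{Sim73,New80}, it follows that
\begin{equation}\label{newman}
\big|\Cov(e^{i\phi(f)},e^{i\phi(g)})\big|\le4\langle\phi(|f|)\phi(|g|)\rangle .
\end{equation}

\section{Scale decomposition}\label{app:scale}

We use the construction of \cite{Bau13}. Let $\varphi\ge0$ be an even Schwartz function with $\hat\varphi$ supported in $[-1,1]$ and $\int_0^\infty t\varphi(t)\dd t=1$. Let $\omega^2$ be the symbol of $-\Delta+m^2$. Define $\Gamma'_s$, for the mollifier and lattice cutoffs respectively, by the symbols
\[
\beta s^2\varphi(s\omega)\hat\chi(\varepsilon p)^2,\qquad\beta s^2\sum_{n\in\Z}\varphi\Big(\frac{2s}\varepsilon(\xi-2\pi n)\Big)\quad\text{with}\quad\xi=2\arcsin\frac{\varepsilon\omega}4 .
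\]
Then $\int_0^\infty\Gamma_s'\frac{\dd s}s=\G_\varepsilon$; on the lattice this uses $\sum_n(\xi-2\pi n)^{-2}=(2\sin\frac\xi2)^{-2}$. Put $\Gamma_s=\Gamma_s'$ for $s\ge\varepsilon$, and $\Gamma_s=\int_0^\varepsilon\Gamma'_u\frac{\dd u}u$ for $\varepsilon/e\le s<\varepsilon$. In a free square we sum the kernels of the torus of side $2L$ over the four reflections, and take the zero mode of $\gamma[\G_{s,\infty}]$ to be uniform modulo $2\pi$.

For $r_0\le s\le r\le r_\bullet$ the following hold, with difference quotients on the lattice.
\begin{itemize}
\item[(D1)] $\Gamma_s$ is positive semidefinite, and $\Gamma_s(x,y)=0$ for $|x-y|\ge Cs$.
\item[(D2)] $|\nabla_x^a\nabla_y^b\Gamma_s|\lesssim s^{-a-b}$ for $a,b\le2$. The same bound holds for $\G_{s,\infty}$ if also $a,b\ge1$.
\item[(D3)] For $x\in\Omega$, $\G_{s,r}(x,x)$ does not depend on $x$ and equals $\frac\beta{2\pi}\log(r/s)+O(1)$.
\item[(D4)] On the torus, fix $s$ and $r$ and let $\varepsilon\to0$. The Gaussian fields with covariances $\Gamma_s$, $\G_{s,r}$ and $\G_{r,\infty}$ can be realized so that they converge in $\mathcal C^2$, almost surely and in every $\mathrm L^p$. The number $\mathsf v_\varepsilon-\G_{r_0,r}(0)$ converges too. The limits do not depend on the cutoff. The limiting $\Gamma_s$ is radial and independent of $L$, and the limiting $\G_{r,\infty}$ converges smoothly on compact sets to a radial kernel as $L\to\infty$.
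\end{itemize}

Property (D1) follows from the Paley--Wiener theorem in the continuum. On the lattice, Poisson summation shows that the symbol is a polynomial of degree at most $2s/\varepsilon$ in $\cos\xi=1-\varepsilon^2\omega^2/8$.

For $s\ge\varepsilon$ the symbols are at most $C_ks^2(1+s\omega)^{-k}$ for every $k$. For $s<\varepsilon$ the symbol of $\Gamma_s$ is $O(\varepsilon^2)$, times $\hat\chi(\varepsilon p)^2$ in the mollified case. This gives (D2). By (D1), diagonal values can be computed on the whole plane, where $\Gamma_s(0)=\frac\beta{2\pi}+O(\varepsilon^2s^{-2}+m^2s^2)$. This gives (D3).

For (D4), extend lattice fields by trigonometric interpolation and use the same Gaussian Fourier coefficients for all cutoffs. The symbols converge to $\beta s^2\varphi(s\sqrt{p^2+m^2})$ and are dominated as above. The number $\mathsf v_\varepsilon-\G_{r_0,r}(0)$ is the sum of the scales above $r$ at mass $1$ on the plane, which converges, and the integral against $\dd s/s$ of the difference between $\Gamma_s(0)$ at masses $1$ and $m$. That difference is at most $C_ms^2$, so dominated convergence applies. The limit $L\to\infty$ is the convergence of Riemann sums in momentum space.

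\section{Polymers}\label{app:poly}

\begin{proof}[Proof of Proposition \ref{white}]
Let $\bar g$ be the mean of $g$ over the torus. By Gaussian domination and the condition on the support,
\[
\log\langle e^{2\phi(\bar g)}\rangle\le2\beta(mL)^{-2}\Big(\int g\Big)^2\le2\beta\|g\|_2^2 .
\]
Also $\|g-\bar g\|_\natural\le2\|g\|_\natural$. By the Cauchy--Schwarz inequality and Lemma \ref{ginibre}, it is enough to prove \eqref{W} for $\int g=0$, in a free square of side $L$ with coupling $\zeta$. It is also enough to show that every sequence of dyadic $\varepsilon\to0$ has a subsequence along which this holds with fixed constants. So Lemma \ref{freeze} is available.

\emph{The expansion.} Divide the square into cells of side $\ell=2^k$. Replace the bonds across each wall by the weight $e^{-J_e^2/2\eta}$. For small $\varepsilon$ this increases $\langle e^{\phi(g)}\rangle$. Write the field in cell $i$ as $2\pi n_i+\omega_i$, with $n_i\in\Z$ and $\bar\theta(\omega_i)\in[-\pi,\pi)$. Then $\langle e^{\phi(g)}\rangle\le\Xi(g)/\Xi(0)$, where
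\[
\Xi(g)=\sum_{n\text{ mod constants}}e^{2\pi\int ng}\;\E\Big[\prod_ie^{\omega_i(g)}\prod_ee^{-(2\pi\nabla_en+J_e(\omega))^2/2\eta}\Big]
\]
and the $\omega_i$ are independent and symmetric.

Write each cell factor, and each wall factor with $\nabla_en=0$, as $1+(\text{factor}-1)$, and expand. Mark the cells and walls where the second term is chosen, and the walls with $\nabla_en\ne0$. A \emph{polymer} is a connected component of the union of the closed cells which are marked or border a marked wall. The four cells around a corner touch each other, so the constraint that $\nabla n$ be curl-free factorizes over polymers. Hence $\Xi(g)$ is a sum, over families of disjoint polymers, of products of activities $w(X,g)$. The symmetry $(n,\omega)\mapsto(-n,-\omega)$ shows that $w(X,g)$ is even in $g$.

\emph{The source.} Let $Y$ be a connected union of $|Y|$ cells, and let $Y^*$ be its neighborhood of radius $2\ell|Y|$ in the maximum norm. Put
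\[
t_Y=\min\Big\{\|g\|_\natural,\;|Y|\sup_{Y^*}|g|\Big\}.
\]
We claim that if $\nabla n$ is supported on walls between cells of $Y$, then
\begin{equation}\label{flux}
\Big|\int ng\Big|\le2\ell^2t_Y\sum_e|\nabla_en| .
\end{equation}
Decompose $n$ into level sets, these into components, and the complement of each component into components. This writes $n$ as a constant plus a sum of terms $\pm\I_A$, where $A$ and $A^c$ are both connected through walls, and the boundaries have total length $\sum_e|\nabla_en|$. The boundary of such an $A$ is a connected curve of $b\le2|Y|$ walls. If $b\ell<L$, one of $A,A^c$ lies in the bounding rectangle of the curve. Otherwise the whole square has side at most $b\ell$ and lies in $Y^*$. Since $\int g=0$, in both cases $|\int_Ag|\le\min\{b\ell\|g\|_\natural,\,b^2\ell^2\sup_{Y^*}|g|\}$. This proves \eqref{flux}.

\emph{The activities.} Let $X\subset Y$, and let $\tau\in\mathbb C$ satisfy $|\tau|t_Y\le t_*\le(4\pi\ell^2)^{-1}$. By \eqref{flux}, $|e^{2\pi\tau\int ng}|\le e^{\sum|\nabla_en|}$. The cells and walls can be split into five classes, each consisting of independent factors. By H\"older's inequality, a marked cell and a marked wall contribute to $|w(X,\tau g)|$ at most
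\[
\|e^{\tau\omega_i(g)}-1\|_5\qquad\text{and}\qquad\|e^{-J_e^2/2\eta}-1\|_5+\sum_{h\ne0}e^{|h|}\|e^{-(2\pi h+J_e)^2/2\eta}\|_5
\]
respectively. Both can be made smaller than any given $\delta>0$. First choose $\eta$ so that $\sum_{h\ne0}e^{|h|-2\pi^2h^2/\eta}<\delta/2$. The variables $J_e$ have uniform Gaussian tails, and Lemma \ref{freeze} lets us choose $k$, and then $\varepsilon$, so that they are as close to $0$ in probability as we like. This handles the walls. Finally choose $t_*$ small depending on $\ell$. This handles the cells, because $\omega_i(g)$ is a neutral functional plus a multiple of the bounded variable $\bar\theta(\omega_i)$.

There are at most $8^{|X|}$ ways to place marks in $X$, and each uses at least $|X|/2$ marks. So $|w(X,\tau g)|\le(8\sqrt\delta)^{|X|}$.

\emph{The logarithm.} We use the following consequence of \cite{KP86}. Given $A_0$, if $|w(X)|\le\delta_0^{|X|}$ with $\delta_0$ small enough, then $\log\Xi=\sum_Y\Phi(Y)$ over connected $Y$, where $\Phi(Y)$ is an analytic function of $(w(X))_{X\subset Y}$ and $|\Phi(Y)|\le A_0^{-|Y|}$.

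Suppose $\|g\|_\natural\le t_*$. The function $\tau\mapsto\Phi(Y,\tau g)$ is even, and it is bounded by $A_0^{-|Y|}$ on the disc of radius $t_*/t_Y\ge1$. Schwarz's lemma gives
\[
\log\frac{\Xi(g)}{\Xi(0)}\le2t_*^{-2}\sum_YA_0^{-|Y|}|Y|^2\sup_{Y^*}|g|^2 .
\]
Since $g$ is constant on unit squares, $\sup_{Y^*}|g|^2\le\int_{Y^*}g^2$. For $A_0$ large, the right side is at most $K_*\|g\|_2^2$.
\end{proof}

\section{Paths}\label{app:paths}

For $\lambda:\Z^2\to[0,\infty)$ write $\lambda(X)=\sum_{x\in X}\lambda_x$ and $\|\lambda\|_\natural=\sup_Q\lambda(Q)/\operatorname{side}(Q)$. Paths have nearest-neighbor steps. That faint paths can be detected in planar noise is known from \cite{ACHZ08,BP13}. We need a version with exponential bounds, which uses only an upper bound on the noise and only test functions of small $\natural$-norm. Step 2 is a variant of the dyadic tree embeddings used in percolation, as in \cite{Rat15}.

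\begin{lem}\label{paths}
Let $\mathsf M$ be a finite measure on subsets $X\subset\Z^2$. Suppose that
\[
\mathsf M(e^{\lambda(X)})\le a\,e^{K\|\lambda\|_2^2}
\]
for all $\lambda\ge0$ supported in $[-R,R]^2$ with $\|\lambda\|_\natural\le t_0$. Then, with $c,C$ depending only on $K$ and $t_0$,
\[
\mathsf M\big(X\text{ contains a path from }0\text{ to }\{|x|_\infty\ge R\}\big)\le Ca\,e^{-cR}.
\]
\end{lem}

\begin{proof}
In this proof $C$ denotes absolute constants, and $t>0$ is small depending on $K$ and $t_0$.

\emph{Step 1: one block.} Let $S$ be a block of $w\times w$ sites and $S^*$ the concentric block of side $3w$. An \emph{arm} is a self-avoiding path which starts in $S$ and stops on first reaching maximum-norm distance $w$ from its start. We claim that for a suitable $w$ there is a finite family $\mathcal T$ of pairs $(\lambda,h)$, with $\lambda$ supported in $S^*$ and $\|\lambda\|_\natural\le Ct$, such that
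\begin{equation}\label{tests}
\text{every arm $\gamma$ has $\lambda(\gamma)\ge h$ for some }(\lambda,h)\in\mathcal T,\qquad\sum_{\mathcal T}e^{9K\|\lambda\|_2^2-h}\le2^{-7}.
\end{equation}

Arms with at least $Hw$ steps are covered by the single pair $\lambda=(t/w)\I_{S^*}$, $h=tH$. Its term in the sum is $e^{81Kt^2-tH}$. Fix the integer $H$ so that this is at most $2^{-8}$.

We now show that a shorter arm is mostly straight at some scale. Let $A$ be a large multiple of $20$, and put $J=40HA^2$ and $w=A^J$. Extend $\gamma$ to the time interval $[0,Hw]$ by keeping it constant after its end. Let $\gamma_j$ be its linear interpolation between times in $A^j\Z$. Then $\gamma_j'$ is the average of $\gamma_0'$ over intervals of length $A^j$. So the differences $\gamma'_{j-1}-\gamma'_j$ are orthogonal in $\mathrm L^2$, and their squared norms sum to at most $Hw$. Hence there is $1\le j\le J/2$ with
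\[
\|\gamma'_{j-1}-\gamma'_j\|_2^2\le2Hw/J .
\]
Put $b=A^{j-1}$ and $n=w/(Ab)$, and divide time into $Hn$ intervals of length $Ab$. Call an interval $I$ \emph{straight} if $\int_I|\gamma'_{j-1}-\gamma_j'|^2\le b/A$. On a straight interval $|\gamma_{j-1}-\gamma_j|\le b$, so $|\gamma-\gamma_j|\le2b$. At most $2HA^2n/J=n/20$ intervals are not straight.

Say the arm ends at horizontal distance $w$ from its start. It crosses the $n/10$ vertical lines at distances $0,10Ab,\dots,w-10Ab$ from the start. The first visits to these lines lie in distinct intervals, each of which ends before the arm does. Choose $n/20$ of these intervals which are straight. For each, round the two endpoints of $\gamma$ to $b\Z^2$, and let the \emph{tube} be the set of sites of $S^*$ within distance $3b$ of the segment joining them.

Each tube contains at least $Ab$ sites of $\gamma$. It has at most $CAb^2$ sites in all, and at most $Cb\operatorname{side}(Q)$ in any square $Q$. It lies within distance $2Ab$ of its line, so the tubes are disjoint. Let $\lambda$ be $t/b$ times the indicator of their union, and put $h=tAn/20$. Then
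\[
\lambda(\gamma)\ge h,\qquad\|\lambda\|_\natural\le Ct,\qquad9K\|\lambda\|_2^2\le CKth\le h/2 .
\]
Given $j$, the function $\lambda$ is determined by the rounded positions of $\gamma$ at times in $Ab\Z$ and by the choice of intervals. So there are at most $(An+2)^2(2A+3)^{2Hn}2^{Hn}\le A^{CHn}$ possibilities. Different $j$ give different $n$, and $\sum_{n\ge1}A^{CHn}e^{-tAn/40}\le2^{-8}$ if $A$ is large. This proves \eqref{tests}.

\emph{Step 2: many blocks.} A \emph{crossing} of a square is a path in it which touches two opposite sides. To a crossing of a square of side $2^n$ we assign a \emph{skeleton}, consisting of $2^n$ of its sites. For $n=0$ it is the single site. For $n\ge1$, suppose the crossing is horizontal. It contains a horizontal crossing of the left half and one of the right half. Stop each of them when its bounding box first has a side of $2^{n-1}$ sites. This gives crossings of two disjoint squares of side $2^{n-1}$, one in each half, and we take the union of their skeletons.

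The number of possible skeletons satisfies $N_n\le2\cdot4^nN_{n-1}^2$, so $N_n\le2^{5\cdot2^n}$. The squares of side $2^k$ in the construction are disjoint and contain $2^k$ skeleton sites each. Any square of side at most $2^k$ meets at most four of them. So a skeleton has at most $8\operatorname{side}(Q)$ sites in any square $Q$.

Tile $\Z^2$ by blocks of side $w$. We may assume $R\ge4w$, and we choose $n$ with $2^n\le R/4w<2^{n+1}$. Suppose $X$ contains a path from $0$ to distance $R$. The blocks it visits before reaching distance $R/2$ contain a crossing of one of the $4^n$ squares of $2^n\times2^n$ blocks which contain the origin. Let $\Sigma$ be its skeleton. For each $S\in\Sigma$, the set $X$ contains an arm from $S$, so $\lambda_S(X)\ge h_S$ for some pair in the corresponding translate of $\mathcal T$.

The sum $\lambda=\sum_{S\in\Sigma}\lambda_S$ is supported in $[-R,R]^2$. The bound on the density of $\Sigma$ gives $\|\lambda\|_\natural\le Ct\le t_0$. The blocks $S^*$ overlap at most nine times, so $\|\lambda\|_2^2\le9\sum_S\|\lambda_S\|_2^2$. Apply Markov's inequality to each possible $\lambda$ and sum using \eqref{tests}. The measure of the event is at most
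\[
a\,4^n\,2^{5\cdot2^n}\,2^{-7\cdot2^n}\le a\,2^{-2^n}\le a\,2^{-R/8w}.\qedhere
\]
\end{proof}

\end{document}
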